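\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\At}{\mathcal{A}}
\newcommand{\Bt}{\mathcal{B}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Ave}{Ave}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{The square-cube problem for Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46B03, 46B20, 47L10, 46L80}
\keywords{Cartesian powers, decomposition method, large coefficient technique, algebra of operators}

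\begin{abstract}
We develop a method for transferring direct sum relations from Banach algebras to Banach spaces. It solves the square-cube problem: there is a separable superreflexive space $X$ such that $X^2$ is isomorphic to $X^3$ although $X$ is not isomorphic to $X^2$. In fact, every arithmetically possible pattern of isomorphisms among the powers of a Banach space occurs. We also obtain two non-isomorphic spaces $X$ and $Y$, each complemented in the other, such that all the sums $X^i\oplus Y^j$ with $i+j\ge 2$ are isomorphic. The method rests on a large coefficient technique for infinite direct sums.
\end{abstract}

\maketitle

\section{Introduction and background}
\noindent
Let us say that a Banach space $X$ has \emph{pattern} $(m,d)\in\NN^2$ if, for $1\le i<j$,
\[
X^i\simeq X^j \iff i\ge m \text{ and } d \text{ divides } j-i.
\]
The relation $X^i\simeq X^j$ is a congruence on $(\NN,+)$. Hence either no two powers of $X$ are isomorphic, or $X$ has exactly one pattern. The first alternative holds for the James space \cite{BP}. The classical spaces have pattern $(1,1)$, that is, they are isomorphic to their squares. This is the hypothesis of Pe{\l}czy\'nski's decomposition method \cite{Pel}, by which two such spaces are isomorphic as soon as each is complemented in the other.

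Gowers \cite{Gow} showed that mutual complementation alone is not enough, and Gowers and Maurey \cite{GM} constructed spaces with pattern $(1,d)$ for every $d$. Further examples were built on their work by Galego \cite{Gal04} and by Ferenczi and Galego \cite{FG}. As far as we know, no space with pattern $(m,d)$ and $m\ge 2$ has been found. The simplest case is the \emph{square-cube problem}:
\[
\textit{does $X^2\simeq X^3$ imply $X\simeq X^2$?}
\]
It arises in Galego's study of the extensions of the decomposition method, for which we refer to \cite{Gal06,Gal08}. The problem is of a different nature from the one solved in \cite{GM}. There a space is told apart from its square by a class in a $K_0$-group, whereas $X^2\simeq X^3$ forces $X$ and $X^2$ to have the same class in $K_0(\Bt(X))$. For unconditional bases and permutative equivalence the answer is positive, as Albiac and Ansorena proved in \cite{AAsq}.

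We answer the question in the negative and show that all patterns $(m,d)$ occur (Theorem~\ref{thm:pattern}). We also show that no relation among sums of two or more copies of the spaces can replace the hypothesis of the decomposition method (Theorem~\ref{thm:SB}). Both results follow from a general principle: any countable system of direct sum relations and non-relations that holds for idempotents over a Banach algebra also holds for separable superreflexive Banach spaces (Theorem~\ref{thm:semigroup}).

We borrow one idea from the treatment of infinite direct sums by Albiac and Ansorena in \cite{AA}, which develops Kalton's large coefficient technique \cite{Kal}. They view a direct sum as a matrix. A gap between two norms forces a complemented vector to peak in some row, a counting argument controls the remaining vectors, and constants are kept independent of the row so that the problem can be settled row by row. We apply the idea of peaking to operators, without using the theorems of \cite{AA}. Strong absoluteness is replaced with a gap between exponents, and an expansion property identifies the row where the peak lies. The outcome is a homomorphism from $\Bt(X)$ into a prescribed Banach algebra.

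Some ingredients have other precedents. Graph-like subspaces of sums of several lattices were used by Komorowski and Tomczak-Jaegermann \cite{KTJ} to rule out unconditional structure. Encoding a commutant by invariant subspaces is a classical algebraic device (see \cite{Bre}). Homomorphisms from $\Bt(X)$ onto $C(K)$-algebras were obtained by Mankiewicz \cite{Man}, with $X$ superreflexive, and by Motakis \cite{Mot}, with far finer control of the kernel than ours. Commutative targets are of no use here, since no two powers of $X$ are isomorphic when $\Bt(X)$ has a character.

The paper is organized as follows. Section~\ref{sect:term} fixes the notation, and Section~\ref{sect:prelim} contains three preparatory lemmas. In Section~\ref{sect:peak} we construct direct sums on which every operator peaks on the diagonal. Section~\ref{sect:transfer} proves the transfer principle, and Section~\ref{sect:examples} applies it.

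\section{Terminology}\label{sect:term}
\noindent
The scalar field $\FF$ is real or complex. We write $\Bt(X)$ for the algebra of bounded operators on $X$, $X\simeq Y$ for isomorphism, and $X\trianglelefteq Y$ if $X$ is isomorphic to a complemented subspace of $Y$. We denote by $\EE$ the class of separable superreflexive spaces that have type $2$ and cotype $q$ for every $q>2$. It is stable under finite sums and closed subspaces. A family of Banach spaces $(X_s)_{s\in S}$ \emph{represents} a commutative semigroup $S$ if
\[
X_s\oplus X_t\simeq X_{s+t} \text{ for all } s,t\in S, \quad\text{and}\quad X_s\not\simeq X_t \text{ whenever } s\ne t.
\]

Algebras, subalgebras and homomorphisms are unital, and $\|1\|=1$ in a Banach algebra. Two idempotent matrices $e$ and $f$ over an algebra $\At$ are \emph{equivalent}, written $e\sim f$, if $e=ab$ and $f=ba$ for some rectangular matrices $a$ and $b$ over $\At$. The classes $[e]$ form a commutative monoid $V(\At)$ under the block diagonal sum, and we write $s\le t$ if $s+v=t$ for some $v\in V(\At)$. This monoid depends only on the ring $\At$. In particular, it does not change when a complex algebra is regarded as a real one. Two idempotent matrices over $\Bt(X)$ are equivalent if and only if their ranges are isomorphic.

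Let $(H,|\cdot|)$ be a Hilbert space and $\Omega$ a finite set. For $f\in H^\Omega$ we put $\|f\|_p=(\sum_{a\in\Omega}|f(a)|^p)^{1/p}$, and $\ell_p(\Omega;H)$ is the resulting space. We write $h\delta_a$ for the function with value $h$ at $a$ and $0$ elsewhere. An operator $t\in\Bt(H)$ acts pointwise on $H^\Omega$, and we call this action $\widehat t$. If $g$ is a permutation of $\Omega$, we set $\pi_gf=f\circ g^{-1}$. Finally, $\Ave$ denotes an arithmetic mean.

\section{Preliminary results}\label{sect:prelim}

\subsection{A lower estimate}
The following standard inequality is the source of our large coefficients.

\begin{lemma}\label{lem:cotype}
Let $2\le q<\infty$, and let $Y$ be a countable $\ell_2$-sum of spaces $\ell_p(\Omega;H)$, where $H$ is separable and the exponents lie in $[2,q]$. Then $Y$ is superreflexive, it has type $2$, and for every finite family $(y_i)$ in $Y$,
\[
\Big(\sum_i\|y_i\|^q\Big)^{1/q}\le 2\Ave_{\pm}\Big\|\sum_i\pm y_i\Big\|.
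\]
\end{lemma}

\begin{proof}
An orthonormal basis of $H$ makes $Y$ a lattice. By Minkowski's inequality it is $2$-convex and $q$-concave with constants $1$, which gives the first two assertions (see \cite[Section 1.f]{LT}). By Khintchine's inequality, applied coordinatewise,
\[
2\Ave_\pm\Big\|\sum_i\pm y_i\Big\|\ge\Big\|\Big(\sum_i|y_i|^2\Big)^{1/2}\Big\|\ge\Big\|\Big(\sum_i|y_i|^q\Big)^{1/q}\Big\|\ge\Big(\sum_i\|y_i\|^q\Big)^{1/q}.\qedhere
\]
\end{proof}

\subsection{Expansion}
Let $G=SL_3(\ZZ)$, and let $\Sigma$ consist of the twelve elementary matrices $I\pm E_{ij}$, $i\ne j$. This is a symmetric generating set. The group $G$ has Kazhdan's property (T) (see \cite{BHV}). That is, there is $c>0$ such that $\max_{g\in\Sigma}\|\pi(g)\xi-\xi\|\ge c\|\xi\|$ for every unitary representation $\pi$ of $G$ and every $\xi$ orthogonal to the invariant vectors.

\begin{lemma}\label{lem:poincare}
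There is a constant $\kappa\ge1$ with the following property. Suppose that $G$ acts on a finite set $\Delta$, and let $E$ be the operator that averages over each orbit. Then, for every Hilbert space $H$ and every $2\le p\le 3$,
\[
\|\Theta-E\Theta\|_p\le\kappa\max_{g\in\Sigma}\|\pi_g\Theta-\Theta\|_p,\quad \Theta\in H^\Delta.
\]
\end{lemma}

\begin{proof}
We may assume that $H$ is complex. Put $U=\frac12(\mathrm{Id}+\Ave_{g\in\Sigma}\pi_g)$. On $\ell_2(\Delta;H)$ the operator $U$ is positive, and by property (T) we have $\|U-E\|\le\theta$ for an absolute constant $\theta<1$. Thus $U^k-E=(U-E)^k$ has norm at most $\theta^k$ on $\ell_2(\Delta;H)$, and at most $2$ on $\ell_\infty(\Delta;H)$. By interpolation, its norm on $\ell_p(\Delta;H)$ is at most $2\theta^{2k/3}$. Fix $k$ so that this number is at most $1/2$. From
\[
\Theta-E\Theta=(\Theta-U^k\Theta)+(U^k-E)(\Theta-E\Theta)
\]
we obtain $\|\Theta-E\Theta\|_p\le 2\|\Theta-U^k\Theta\|_p\le 2k\|\Theta-U\Theta\|_p$. Hence $\kappa=k$ works.
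\end{proof}

We will use the action of $G$ on the projective plane $\Omega$ over a prime field. These planes are arbitrarily large, and the action is doubly transitive. So $G$ has two orbits on $\Omega\times\Omega$, namely the diagonal and its complement.

\subsection{A Hilbert space inside a Banach algebra}
The next lemma allows us to work with Hilbertian rows whatever the algebra is.

\begin{lemma}\label{lem:hilbert}
Let $c_1,c_2,c_3$ be elements of norm at most $1/2$ in a Banach algebra $\At$. There is a linear subspace $H$ of $\At$, with $1\in H$, which is a separable Hilbert space for a norm $|\cdot|$ such that:
\begin{enumerate}[label=(\roman*)]
\item the inclusion of $H$ into $\At$ is compact and has norm at most $2$;
\item the maps $h\mapsto c_ih$ and $\rho_i\colon h\mapsto hc_i$ are contractions of $H$; and
\item for all $t\in\Bt(H)$ and $h\in H$,
\[
\|t(h)-t(1)h\|_\At\le 26\,|h|\max_i\|t\rho_i-\rho_it\|.
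\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the set of finite words in the letters $1,2,3$. For $w\in\mathcal W$ let $c_w$ be the corresponding product, the empty product being $1$. Since $\sum_w\|c_w\|^2\le\sum_{k\ge0}(3/4)^k=4$, the map
\[
q\colon\ell_2(\mathcal W)\to\At,\qquad q(\xi)=\sum_w\xi_wc_w,
\]
has norm at most $2$ and is a norm limit of finite rank operators. Let $H$ be its range, with the norm of $\ell_2(\mathcal W)/\ker q$. Then (i) holds. So does (ii), because both multiplications lift to isometries of $\ell_2(\mathcal W)$.

Given $h\in H$, take a preimage of minimal norm and sort the words by their last letter. This gives
\[
h=\alpha1+\sum_{i=1}^3h_ic_i,\qquad \alpha\in\FF,\quad h_i\in H,\quad \sum_{i=1}^3|h_i|^2\le|h|^2.
\]
Put $\delta=\max_i\|t\rho_i-\rho_it\|$, and define a bounded operator $B\colon H\to\At$ by $Bh=t(h)-t(1)h$. We have $B1=0$ and
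\[
B(h_ic_i)=(t\rho_i-\rho_it)(h_i)+(Bh_i)c_i.
\]
Hence $\|B\|\le\sqrt3\,(2\delta+\|B\|/2)$, and so $\|B\|\le26\delta$.
\end{proof}

\section{Infinite direct sums whose operators peak on the diagonal}\label{sect:peak}
\noindent
This section contains the main construction. The constant $\kappa$ is that of Lemma~\ref{lem:poincare}.

\begin{theorem}\label{thm:peak}
Let $\rho_1,\rho_2,\rho_3$ be contractions on a separable Hilbert space $H$, and let $\mathcal C$ be their commutant in $\Bt(H)$. Put $K=60\kappa+20$. There are a space $X\in\EE$, a homomorphism $\Psi\colon\mathcal C\to\Bt(X)$, and linear maps $\phi_n\colon\Bt(X)\to\Bt(H)$, $n\in\NN$, of norm at most $4$, such that for all $S,T\in\Bt(X)$:
\begin{enumerate}[label=(\alph*)]
\item $\phi_n(\Psi(t))=t$ for every $t\in\mathcal C$;
\item $\|\phi_n(ST)-\phi_n(S)\phi_n(T)\|\le K\|S\|\,\|T\|/n$; and
\item $\|\phi_n(T)\rho_i-\rho_i\phi_n(T)\|\le K\|T\|/n$ for $i=1,2,3$.
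\end{enumerate}
\end{theorem}

We first define the space. It is an $\ell_2$-sum of spaces $X_n$, each isomorphic to a Hilbert space. Suppose that $X_1,\dots,X_{n-1}$ have been defined. There is $\beta\ge0$ such that
\begin{equation}\label{eq:beta}
\Big(\sum_i\|y_i\|^2\Big)^{1/2}\le\beta\max_\pm\Big\|\sum_i\pm y_i\Big\|
\end{equation}
for all finite families in the $\ell_2$-sum of these $n-1$ spaces. We omit the index $n$ from the parameters that follow. Put $\eps=1/n$, and fix exponents
\[
2+\frac1n=p_0>p_1>\dots>p_{18}=2+\frac1{n+1}.
\]
Set $\lambda_0=1$, and choose $m_0\in\NN$ with
\begin{equation}\label{eq:m0}
4(\beta+2)\,m_0^{1/p_0}\le\eps\, m_0^{1/p_1}.
\end{equation}
Next choose $\lambda_j>0$ and $m_j\in\NN$, $1\le j\le18$, so that
\begin{equation}\label{eq:scales}
\lambda_l\,m_j^{1/p_l}\le\frac{\eps}{18}\,\lambda_j\,m_j^{1/p_j},\qquad 0\le j,l\le18,\quad l\ne j.
\end{equation}
This is done recursively. At step $j$ we first take $\lambda_j$ small enough for the inequalities that involve $m_0,\dots,m_{j-1}$. We then take $m_j$ large enough for those with $l<j$, which is possible because $p_j<p_l$. The case $j=0$ of \eqref{eq:scales} gives
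\begin{equation}\label{eq:lambda}
\sum_{l=1}^{18}\lambda_l\le\eps.
\end{equation}
Finally, let $\Omega$ be a projective plane over a prime field whose cardinality $M$ satisfies
\begin{equation}\label{eq:M}
M\ge\eps^{-3}\max_{0\le j\le 18}m_j\quad\text{and}\quad 4(M-1)^{1/p_0-1/p_1}\le\eps\lambda_1.
\end{equation}

Let $W=H^\Omega$, and let $R_2,\dots,R_{18}$ be a list of the seventeen operators
\[
0,\quad \mathrm{Id},\quad \pi_g\ (g\in\Sigma),\quad \widehat{\rho_1},\quad\widehat{\rho_2},\quad\widehat{\rho_3}
\]
on $W$. They are contractions for all the norms $\|\cdot\|_p$. Define $Q_j\colon W\oplus W\to W$ by
\[
Q_1(f,f')=f,\qquad Q_j(f,f')=f'-R_jf,\quad 2\le j\le18.
\]
The space $X_n$ is $W\oplus W$ with the norm given by
\[
\|(f,f')\|^2=\|f\|_{p_0}^2+\|f'\|_{p_0}^2+\sum_{j=1}^{18}\lambda_j^2\,\|Q_j(f,f')\|_{p_j}^2.
\]
As $\Omega$ is finite, $X_n$ is isomorphic to a Hilbert space. We put $X=(\bigoplus_{n=1}^\infty X_n)_{\ell_2}$, regard $X_n$ as a subspace of $X$, and denote by $P_n$ the canonical projection onto it.

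The space $X$ embeds isometrically into a space as in Lemma~\ref{lem:cotype} with $q=3$. Given any $q>2$, the lemma also applies to the sum of all but finitely many of the spaces $X_n$. Therefore $X\in\EE$.

From now on $n$ is fixed. For $x\in X$ with $P_nx=(f,f')$ we put $E_ax=f(a)$, so that $E_a\colon X\to H$ is a contraction for each $a\in\Omega$. We also consider the seminorm
\[
\nu(x)=\Big(\sum_{k\ne n}\|P_kx\|^2+\sum_{j=1}^{18}\lambda_j^2\,\|Q_jP_nx\|_{p_j}^2\Big)^{1/2},
\]
for which
\begin{equation}\label{eq:split}
\|x\|\le\|f\|_{p_0}+\|f'\|_{p_0}+\nu(x).
\end{equation}

A family $(y_a)_{a\in\Omega}$ in $X_n$ will be called \emph{elementary} if $y_a=(h\delta_a,h'\delta_{\sigma(a)})$ for some $h,h'$ in the unit ball of $H$ and some permutation $\sigma$ of $\Omega$. If $y=\sum_{a\in\Lambda}\pm y_a$ with $|\Lambda|=m$, then both coordinates of $y$ have $\|\cdot\|_p$-norm at most $m^{1/p}$. Hence
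\begin{equation}\label{eq:upper}
\|y\|\le2\sum_{l=0}^{18}\lambda_l\,m^{1/p_l},
\end{equation}
and the term with $l=j\ge1$ can be omitted if $Q_jy=0$. In particular, $\|y_a\|\le4$ by \eqref{eq:lambda}. The maps in Theorem~\ref{thm:peak} are the diagonal averages
\[
\phi_n(T)h=\Ave_{a\in\Omega}E_aT(h\delta_a,0),\qquad T\in\Bt(X),\quad h\in H.
\]
Clearly $\|\phi_n(T)\|\le4\|T\|$. Two lemmas will reduce the proof of the theorem to a few lines. The first one is the counting step.

\begin{lemma}\label{lem:count}
Let $T\in\Bt(X)$ with $\|T\|\le1$, and let $(y_a)_{a\in\Omega}$ be an elementary family.
\begin{enumerate}[label=(\roman*)]
\item We have $\Ave_a\nu(Ty_a)\le5\eps$.
\item If $1\le j\le 18$ and $Q_jy_a=0$ for all $a\in\Omega$, then
\[
\Big(\Ave_a\|Q_jP_nTy_a\|_{p_0}^{p_0}\Big)^{1/p_0}\le10\eps.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Split $\nu$ into the part that comes from $X_1,\dots,X_{n-1}$ and the rest. The rest involves only exponents in $[2,p_1]$. So \eqref{eq:beta} and Lemma~\ref{lem:cotype} give
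\[
\Big(\sum_i\nu(x_i)^{p_1}\Big)^{1/p_1}\le(\beta+2)\max_\pm\Big\|\sum_i\pm x_i\Big\|
\]
for all finite families in $X$. Suppose that $\nu(Ty_a)>\eps$ for all $a$ in a set $\Lambda$ with $|\Lambda|=m_0$. By \eqref{eq:upper} and \eqref{eq:scales},
\[
\eps\,m_0^{1/p_1}<(\beta+2)\max_\pm\Big\|\sum_{a\in\Lambda}\pm y_a\Big\|\le4(\beta+2)\,m_0^{1/p_0},
\]
which contradicts \eqref{eq:m0}. So fewer than $m_0\le\eps^3M$ points satisfy $\nu(Ty_a)>\eps$. At these points $\nu(Ty_a)\le4$, and (i) follows.

(ii) Supp that $\|Q_jP_nTy_a\|_{p_j}>4\eps$ for all $a$ in a set $\Lambda$ with $|\Lambda|=m_j$. By \eqref{eq:upper} without its $j$th term, and by \eqref{eq:scales}, all the sums $y=\sum_{a\in\Lambda}\pm y_a$ satisfy $\|y\|\le2\eps\lambda_jm_j^{1/p_j}$. Lemma~\ref{lem:cotype}, applied in $\ell_{p_j}(\Omega;H)$, yields the contradiction
\[
4\eps\,m_j^{1/p_j}<2\max_\pm\|Q_jP_nTy\|_{p_j}\le\frac{2}{\lambda_j}\max_\pm\|y\|\le4\eps\,m_j^{1/p_j}.
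\]
Since $\|\cdot\|_{p_0}\le\|\cdot\|_{p_j}$, we conclude that $\|Q_jP_nTy_a\|_{p_0}\le4\eps$ outside a set of at most $\eps^3M$ points. On that set $\|Q_jP_nTy_a\|_{p_0}\le\sqrt2\,\|Ty_a\|\le6$. As $p_0\le3$, the mean in (ii) is at most $4\eps+6\eps^{3/p_0}\le10\eps$.
\end{proof}

The second lemma locates the peak.

\begin{lemma}\label{lem:diagonal}
Let $T\in\Bt(X)$ with $\|T\|\le1$, and put $t=\phi_n(T)$. Then $\|t\rho_i-\rho_it\|\le60\eps$ for $i=1,2,3$, and
\[
\Ave_a\big\|T(h\delta_a,0)-(t(h)\delta_a,0)\big\|\le K\eps\,|h|,\qquad h\in H.
\]
\end{lemma}

\begin{proof}
For a bounded operator $U$ on $W$ put
\[
N(U)=\sup_{|h|\le1}\Big(\Ave_a\|U(h\delta_a)\|_{p_0}^{p_0}\Big)^{1/p_0}.
\]
This is a seminorm. Let $R$ be one of the operators $R_j$. It is a contraction, and $R(h\delta_a)=h'\delta_{\sigma(a)}$, where $|h'|\le|h|$ and neither $h'$ nor the permutation $\sigma$ depends on $a$. Hence $N(RU)\le N(U)$ and $N(UR)\le N(U)$.

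Write $P_nT(f,f')=(Af+Bf',Cf+Df')$. We apply Lemma~\ref{lem:count}~(ii) with $j=1$ to the family $y_a=(0,h\delta_a)$, and with $j\ge2$ to the family $y_a=(h\delta_a,R_j(h\delta_a))$. This gives
\[
N(B)\le10\eps,\qquad N(C+DR-RA-RBR)\le10\eps
\]
for every $R$ in the list. Taking $R=0$ we get $N(C)\le10\eps$, and therefore $N(DR-RA)\le30\eps$ for every $R$. Taking $R=\mathrm{Id}$ we get $N(D-A)\le30\eps$. Consequently,
\begin{equation}\label{eq:commute}
N(AR-RA)\le60\eps,\qquad R\in\{R_2,\dots,R_{18}\}.
\end{equation}
Since $(t\rho_i-\rho_it)(h)$ is the mean over $a$ of the value at $a$ of $(A\widehat{\rho_i}-\widehat{\rho_i}A)(h\delta_a)$, the first assertion follows.

Fix $h$ with $|h|\le1$, and define $\Theta\colon\Omega\times\Omega\to H$ by $\Theta(b,a)=(A(h\delta_a))(b)$. For $g\in\Sigma$,
\[
\Theta(gb,ga)-\Theta(b,a)=\big((A\pi_g-\pi_gA)(h\delta_a)\big)(gb).
\]
By \eqref{eq:commute} and Lemma~\ref{lem:poincare},
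\[
\|\Theta-E\Theta\|_{p_0}\le60\kappa\eps M^{1/p_0}.
\]
The function $E\Theta$ takes the value $t(h)$ on the diagonal and some value $h_0$ off the diagonal. By the definition of $Q_1$, we have $\lambda_1\|A(h\delta_a)\|_{p_1}\le\|T(h\delta_a,0)\|\le4$ for every $a$. H\"older's inequality then gives $|h_0|\le4\lambda_1^{-1}(M-1)^{-1/p_1}$, so that $(M-1)^{1/p_0}|h_0|\le\eps$ by \eqref{eq:M}. We infer that
\[
N(A-\widehat t\,)\le(60\kappa+1)\eps.
\]
By \eqref{eq:split}, the norm of $T(h\delta_a,0)-(t(h)\delta_a,0)$ is at most
\[
\|(A-\widehat t\,)(h\delta_a)\|_{p_0}+\|C(h\delta_a)\|_{p_0}+\nu(T(h\delta_a,0))+\nu((t(h)\delta_a,0)).
\]
The means of the first two terms are at most $(60\kappa+1)\eps$ and $10\eps$. The mean of the third is at most $5\eps$ by Lemma~\ref{lem:count}~(i). The fourth is at most $4\eps$ by \eqref{eq:lambda}, since $|t(h)|\le4$. These bounds add up to $K\eps$.
\end{proof}

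\begin{proof}[Proof of Theorem~\ref{thm:peak}]
For $t\in\mathcal C$ let $\Psi(t)$ act on each $X_n$ by $(f,f')\mapsto(\widehat tf,\widehat tf')$. The operator $\widehat t$ commutes with every $R_j$, so $Q_j\Psi(t)=\widehat t\,Q_j$ on $X_n$. Hence $\|\Psi(t)\|\le\|t\|$. It is clear that $\Psi$ is a homomorphism and that (a) holds. Part (c) is contained in Lemma~\ref{lem:diagonal}. Part (b) follows from the same lemma and the identity
\[
\phi_n(ST)h-\phi_n(S)\phi_n(T)h=\Ave_aE_aS\big(T(h\delta_a,0)-((\phi_n(T)h)\delta_a,0)\big).\qedhere
\]
\end{proof}

\section{From Banach algebras to Banach spaces}\label{sect:transfer}
\noindent
We now pass to the limit in Theorem~\ref{thm:peak}.

\begin{theorem}\label{thm:hom}
Let $\At$ be a Banach algebra, and let $\At_0$ be the subalgebra generated algebraically by a countable subset. There are a space $X\in\EE$, a homomorphism $\Psi\colon\At_0\to\Bt(X)$, and a bounded homomorphism $\Phi\colon\Bt(X)\to\At$ such that $\Phi(\Psi(a))=a$ for all $a\in\At_0$.
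\end{theorem}

\begin{proof}
Assume first that $\At_0$ has three generators $c_1,c_2,c_3$, which we may take of norm at most $1/2$. Let $H$ and $\rho_i$ be as in Lemma~\ref{lem:hilbert}, and apply Theorem~\ref{thm:peak}. Left multiplication by an element of $\At_0$ is a bounded operator on $H$ that commutes with each $\rho_i$. So we obtain a homomorphism $\Psi\colon\At_0\to\Bt(X)$ with $\phi_n(\Psi(a))(1)=a$.

Fix a free ultrafilter $\mathcal U$ on $\NN$. Since the inclusion of $H$ into $\At$ is compact, the limit
\[
\Phi(T)=\lim_{\mathcal U}\phi_n(T)(1)
\]
exists in the norm of $\At$. The map $\Phi$ is linear and bounded, and $\Phi(\Psi(a))=a$. Given $S,T\in\Bt(X)$, the vectors $h_n=\phi_n(T)(1)$ are bounded in $H$. Using Theorem~\ref{thm:peak}~(b), and then Theorem~\ref{thm:peak}~(c) together with Lemma~\ref{lem:hilbert}~(iii), we get
\[
\Phi(ST)=\lim_{\mathcal U}\phi_n(S)(h_n)=\lim_{\mathcal U}\phi_n(S)(1)\,h_n=\Phi(S)\Phi(T).
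\]

In general, let $(g_i)_{i\ge0}$ be generators of $\At_0$ of norm at most $1$. Let $\At'$ be the Banach algebra of matrices $(a_{ij})_{i,j\ge0}$ over $\At$ with $\sup_j\sum_i\|a_{ij}\|<\infty$. It contains the forward shift $s$, the backward shift $s'$, and the diagonal matrix $\gamma$ with entries $g_i$. Let $\At_0'$ be the algebra generated by these three elements. The idempotent $e=1-ss'$ is the matrix unit at $(0,0)$, and we identify $\At$ with the corner $e\At'e$. The identity $e(s')^i\gamma s^ie=g_i$ shows that $\At_0\subseteq\At_0'$.

The first part of the proof provides $X'$, $\Psi'$ and $\Phi'$ for $\At'$ and $\At_0'$. Let $X$ be the range of the projection $\Psi'(e)$, and identify $\Bt(X)$ with the corner $\Psi'(e)\Bt(X')\Psi'(e)$. Since $\Phi'(\Psi'(e))=e$, the restrictions of $\Psi'$ to $\At_0$ and of $\Phi'$ to $\Bt(X)$ have the required properties.
\end{proof}

The transfer principle announced in the introduction follows.

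\begin{theorem}\label{thm:semigroup}
For a countable commutative semigroup $S$ the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $S$ is represented by a family of Banach spaces.
\item $S$ embeds into $V(\At)$ for some Banach algebra $\At$.
\item $S$ is represented by a family $(X_s)_{s\in S}$ of spaces in $\EE$.
\end{enumerate}
Moreover, if $S\subseteq V(\At)$, the family in \textup{(iii)} can be chosen so that $X_s\trianglelefteq X_t$ if and only if $s\le t$ in $V(\At)$.
\end{theorem}

\begin{proof}
Obviously (iii) implies (i). Suppose that $(Y_s)_{s\in S}$ represents $S$, and let $Y$ be the $\ell_2$-sum of $\FF$ and the spaces $Y_s$. The classes of the coordinate projections give an embedding of $S$ into $V(\Bt(Y))$. Thus (i) implies (ii).

Assume that $S\subseteq V(\At)$. For each $s\in S$ pick an idempotent matrix $e_s$ in the class $s$. For all $s,t\in S$ pick matrices that implement $e_s\oplus e_t\sim e_{s+t}$. Whenever $s\le t$, pick also an idempotent matrix $f$ and matrices that implement $e_s\oplus f\sim e_t$. Apply Theorem~\ref{thm:hom} to the algebra $\At_0$ generated by the countably many entries of all these matrices, and extend $\Psi$ and $\Phi$ entrywise to matrices.

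Let $X_s$ be the range of $\Psi(e_s)$, which is a complemented subspace of a power of $X$. Applying $\Psi$ to the chosen matrices shows that $X_s\oplus X_t\simeq X_{s+t}$, and that $X_s\trianglelefteq X_t$ if $s\le t$. If $X_s\simeq X_t$, then $\Psi(e_s)\sim\Psi(e_t)$ over $\Bt(X)$, and applying $\Phi$ gives $s=t$. Likewise, if $X_s\trianglelefteq X_t$, then $\Psi(e_s)\oplus F\sim\Psi(e_t)$ for some idempotent matrix $F$ over $\Bt(X)$, and so $s+[\Phi(F)]=t$.
\end{proof}

\section{Applications and Examples}\label{sect:examples}
\noindent
It remains to choose suitable algebras. Those below are complex, and we regard them as real algebras when $\FF$ is the real field.

\subsection{Isomorphisms between powers}
We use a nontrivial continuous field of Hilbert spaces. Such fields go back to Dixmier and Douady \cite{DD}. The Chern class argument is of the kind used by R{\o}rdam \cite{Ror97,Ror03}, and the $C^*$-algebraic counterpart of Theorem~\ref{thm:pattern} is known (see \cite{Gip}). We include the proof because we will need its details later.

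Fix $m\in\NN$, and put $Z=(\CP^{m-1})^\NN$ and $L=\ell_2(\NN;\CC^m)$. Let $\At_m$ be the Banach algebra of bounded functions $a\colon Z\to\Bt(L)$ such that $a$ and $a^*$ are strongly continuous, with the supremum norm. By means of constant unitaries, functions of this kind acting between any two separable infinite-dimensional Hilbert spaces can be regarded as elements of $\At_m$. For $z=(z_j)_{j=1}^\infty\in Z$, let $p_j(z)$ be the orthogonal projection of $L$ onto the line $z_j$ in the $j$th copy of $\CC^m$. Then $p=\sum_jp_j$ is a projection in $\At_m$. Let $\Pi_J$ be the projection of $L$ onto the first $J$ copies of $\CC^m$. Over $Z_J=(\CP^{m-1})^J$, the range of $p_j$, $j\le J$, is the tautological line bundle $\gamma_j$ of the $j$th factor.

\begin{proposition}\label{prop:DD}
Put $x=[p]$ and $u=[1]$ in $V(\At_m)$. Then $kx=u$ for all $k\ge m$, and $u\not\le(m-1)x$.
\end{proposition}

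\begin{proof}
First we check that $u+v=u$ for every $v=[f]\in V(\At_m)$. The class $v_\infty$ of the infinite diagonal sum $f\oplus f\oplus\cdots$ satisfies $v_\infty+v=v_\infty$ and $v_\infty\le u$, and the claim follows.

Let $\xi_{j,1},\dots,\xi_{j,m}$ be the unit vectors of the $j$th copy of $\CC^m$. The vectors
\begin{equation}\label{eq:section}
\sigma_j(z)=\big(p_j(z)\xi_{j,1},\dots,p_j(z)\xi_{j,m}\big)\in L^m
\end{equation}
depend continuously on $z$. They are mutually orthogonal, and they have norm one because $p_j(z)$ has trace one. They define an isometry from $\ell_2$ into $(p(z)L)^m$ which is strongly continuous in $z$, as is its adjoint. Hence $u\le mx$. By the first paragraph, $kx=u$ for all $k\ge m$.

Suppose that $u\le(m-1)x$. Then $m\ge2$, and there is a continuous, nowhere vanishing map $\sigma\colon Z\to L^{m-1}$ with $\sigma(z)\in(p(z)L)^{m-1}$. Since $Z$ is compact, $\sigma$ still vanishes nowhere after we apply $\Pi_J$ to each of its coordinates, provided that $J$ is large. Fixing the coordinates $z_j$ with $j>J$, we obtain a nowhere vanishing section of $(\gamma_1\oplus\dots\oplus\gamma_J)^{\oplus(m-1)}$ over $Z_J$. But the top Chern class of this bundle is $\pm\prod_{j\le J}t_j^{m-1}$, which is not zero in $H^*(Z_J;\ZZ)=\ZZ[t_1,\dots,t_J]/(t_1^m,\dots,t_J^m)$.
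\end{proof}

\begin{theorem}\label{thm:pattern}
For all $m,d\in\NN$ there is a space $X\in\EE$ with pattern $(m,d)$. Moreover, if $i<m$, then $X^{i+1}$ is not isomorphic to a complemented subspace of $X^i$.
\end{theorem}

\begin{proof}
Let $w$ be the class of the unit of the Cuntz algebra $\mathcal O_{d+1}$. We have $(d+1)w=w$, and $K_0(\mathcal O_{d+1})$ is cyclic of order $d$, generated by the unit \cite{Cun}. So, for $i,j\ge1$, $iw=jw$ if and only if $d$ divides $j-i$. Consider
\[
s=(x,w)\in V(\At_m)\times V(\mathcal O_{d+1})=V(\At_m\times\mathcal O_{d+1}).
\]
If $(i+1)x\le ix$, then by induction $kx\le ix$ for every $k$. This gives $u\le ix$, and so $i\ge m$ by Proposition~\ref{prop:DD}. Therefore, for $1\le i<j$, we have $is=js$ if and only if $i\ge m$ and $d$ divides $j-i$. Also, $(i+1)s\not\le is$ when $i<m$. Apply Theorem~\ref{thm:semigroup} to the semigroup generated by $s$, and take $X=X_s$.
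\end{proof}

\begin{example}
For $m=2$ and $d=1$ we obtain a separable superreflexive space with
\[
X^2\simeq X^3\quad\text{and}\quad X\not\simeq X^2,
\]
which solves the square-cube problem. If $Y=X^2$, then $X^2\simeq Y^2$ although $Y$ is not even isomorphic to a complemented subspace of $X$. In contrast, a space with pattern $(1,d)$ contains complemented copies of all its powers.
\end{example}

\subsection{The limits of the decomposition method}
In the last example $X$ and $Y$ are not mutually complemented. We now add that property. We need the following form of Bott periodicity, due to Atiyah \cite{Ati}. Let $E$ be a complex vector bundle over a compact space $Z_0$, and let $f$ be a continuous family of automorphisms of $E$ parametrized by the unit circle. Let $F$ be the bundle over $Z_0\times S^2$ obtained by clutching $E$ with $f$. If $\ind T_f\in K(Z_0)$ is the index of the family of Toeplitz operators with symbol $f$, then
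\begin{equation}\label{eq:bott}
[F]=[E]\pm(\ind T_f)([\eta]-1)\quad\text{in } K(Z_0\times S^2).
\end{equation}
Here $\eta$ is the Hopf bundle over $S^2$, and the sign depends only on conventions.

\begin{theorem}\label{thm:SB}
There are non-isomorphic spaces $X,Y\in\EE$ such that $X\trianglelefteq Y$, $Y\trianglelefteq X$, and $X^i\oplus Y^j\simeq X^2$ for all integers $i,j\ge0$ with $i+j\ge2$.
\end{theorem}

\begin{proof}
We keep the above notation with $m=2$. Let $\mathcal T$ be the Toeplitz $C^*$-algebra on the Hardy space $H^2$. Let $\tau\in\mathcal T$ be the unilateral shift, put $e=1-\tau\tau^*$, and let $\mathcal T_0$ be the ideal of operators whose symbol vanishes at the point $1$. Let $\mathcal I$ be the space of norm continuous functions from $Z$ into the spatial tensor product $\mathcal K(L)\otimes\mathcal T_0$, where $\mathcal K(L)$ denotes the compact operators. Multiplication on either side by $a\otimes1$, $a\in\At_2$, preserves $\mathcal I$. Hence
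\[
\At=(\At_2\otimes1)\oplus\mathcal I
\]
is a Banach algebra for the sum norm, and $\chi(a\otimes1+k)=a$ defines a homomorphism $\chi\colon\At\to\At_2$. Fix a rank one projection $q$ on $L$, put $p'=p\otimes1$, and consider the following elements of $V(\At)$:
\[
x=[p'],\quad u=[1],\quad g=[q\otimes e],\quad g_1=[p_1\otimes e],\quad y=x+g.
\]

Let $r$ be $q$ or $p_1$. The partial isometry $r\otimes\tau=r\otimes1+r\otimes(\tau-1)$ and its adjoint belong to $\At$, so $[r\otimes1]+[r\otimes e]=[r\otimes1]$. It follows that $u+g=u$ and $x+g_1=x$. By Proposition~\ref{prop:DD},
\[
ix+jy=(i+j)x+jg=u,\qquad i+j\ge2.
\]
The section $\sigma_1$ in \eqref{eq:section} shows that $g\le2g_1$. Hence $x\le y\le x+2g_1=x$. By Theorem~\ref{thm:semigroup}, it only remains to prove that $x\ne y$.

Suppose that $x+g=x$. Then there are $U,U'\in p'\At p'$ such that $UU'=p'$ and $p'-U'U\sim q\otimes e$. Since $\chi(q\otimes e)=0$, the elements $\chi(U)$ and $\chi(U')$ are mutually inverse in $p\At_2p$. We replace $U$ with $(\chi(U')\otimes1)U$ and $U'$ with $U'(\chi(U)\otimes1)$. This changes neither product, and now $U=p'+k$ with $k\in p'\mathcal Ip'$.

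The operators $1+k(z)$ on $L\otimes H^2$ depend continuously on $z$ in norm. They are onto, and their kernels are the ranges of $(p'-U'U)(z)$, which form a trivial line bundle. So $1+k$ is a Fredholm family with index $1\in K(Z)$. The functions $k_J=(\Pi_J\otimes1)k(\Pi_J\otimes1)$ converge uniformly to $k$. Thus, for $J$ large, $1+k_J$ is also a Fredholm family with index $1$.

Fix the coordinates $z_j$ with $j>J$, and put $E=\gamma_1\oplus\dots\oplus\gamma_J$. Over $Z_J$, the family $1+k_J$ is the direct sum of an identity and a Fredholm family in $\operatorname{End}(E)\otimes\mathcal T$. The symbol $f$ of the latter is invertible, and $\ind T_f=1$. Let $F$ be the corresponding bundle over $Z_J\times S^2$, which has rank $J$. Put $b=c_1(\eta)$, so that $b^2=0$. By \eqref{eq:bott}, the total Chern class of $F$ is $c(E)(1\pm b)$. Therefore
\[
c_{J+1}(F)=\pm c_J(E)\,b=\pm t_1\cdots t_J\,b\ne0,
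\]
which is impossible for a bundle of rank $J$.
\end{proof}

\begin{remark}
We do not know whether every countable commutative semigroup is represented by Banach spaces. Theorem~\ref{thm:semigroup} reduces this to a question about Banach algebras. Nor do we know whether a space with pattern $(2,1)$ can have an unconditional basis. By \cite{AAsq}, the square and the cube of such a basis could not be permutatively equivalent.
\end{remark}

\end{document}
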